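\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Rem}[equation]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Length}{\operatorname{Length}}

\title[Uniqueness of blowups for Lagrangian and symplectic flows]{Uniqueness of blowups for Lagrangian and symplectic mean curvature flow of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that tangent flows are unique at the first singular time of a zero Maslov Lagrangian, or a symplectic, mean curvature flow in a K\"ahler--Einstein surface. The blowup may consist of any number of planes, in any position and with any multiplicities. The uniqueness is effective and comes from a sharp logarithmic \L ojasiewicz inequality.
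\end{abstract}

\maketitle

\section{Introduction}

A singularity of a mean curvature flow (MCF) $\Sigma_t$ at $(x_0,T)$ is studied by magnifying it. The flows $\lambda^{-1}(\Sigma_{T+\lambda^2 t}-x_0)$, $t<0$, converge along sequences $\lambda\to 0$ to \emph{tangent flows}, which are self-similar by Huisken's monotonicity formula, \cite{H}. The uniqueness problem asks whether all sequences give the same limit.

We solve this problem for the two classical kinds of flows of surfaces in four dimensions. Let $M$ be $\CC^2$ or a compact K\"ahler--Einstein surface, with complex structure $I$ and K\"ahler form $\omega$. Let $\Sigma_t$, $0\le t<T<\infty$, be a smooth MCF of closed oriented immersed surfaces in $M$, and suppose that one of the following holds:
\begin{enumerate}
\item[(L)] $\Sigma_0$ is Lagrangian and its mean curvature vector is $H=I\,\nabla\theta$ for a real valued function $\theta$. When $M$ is Calabi--Yau, this says that the Maslov class vanishes.
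\item[(S)] $\Sigma_0$ is symplectic, i.e., $\cos\alpha=\omega(e_1,e_2)>0$ for positive orthonormal tangent frames.
\end{enumerate}
Both conditions are preserved by the flow. The first is the setting of the conjectures of Thomas--Yau, \cite{TY}, and Joyce, \cite{J}, and Neves showed that singularities do occur there, \cite{N3}. Following work of Wang, \cite{Wa}, Chen--Li, \cite{CL1,CL2}, and Neves, \cite{N1}, the tangent flows are known to be unions of planes. In the Lagrangian case, Neves also proved that the Lagrangian angles of the planes do not depend on the sequence. We show that the planes themselves do not:

\begin{Thm}\label{t:main}
Suppose that (L) or (S) holds. For each $x_0\in M$, the tangent flow at $(x_0,T)$ is unique. It is a static finite union $\cC$ of planes through the origin, with integer multiplicities.\footnote{The union is empty if the flow does not reach $x_0$. The number of planes, counted with multiplicity, is the Gaussian density at $(x_0,T)$.}
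\end{Thm}

The closest earlier result is due to Lotay--Schulze--Sz\'ekelyhidi, \cite{LSS1}. They proved uniqueness for rational zero Maslov flows in a Calabi--Yau surface when some tangent flow is a pair of transverse planes. See \cite{LS,CQZ} for related work on Lagrangian flows. For general flows, uniqueness is known for multiplicity one tangent flows that are compact, \cite{Sc}, cylindrical, \cite{CM1}, or asymptotically conical, \cite{CS}. It has recently been obtained at the first singular time of embedded surfaces in $\RR^3$, \cite{O}; see also \cite{FH} for minimal cones with smooth links. For lines with multiplicity in curve shortening flow, see \cite{CSSZ,Su}. In Theorem \ref{t:main}, the planes can have any multiplicity and can meet along lines, so the flow need not be a graph over $\cC$ on any annulus.

\vskip1mm
Colding and Minicozzi, \cite{CM2}, made their cylindrical uniqueness theorem effective. This allowed them to answer a question of White about rescalings with moving centers. Theorem \ref{t:main} is effective in the same sense, and here the flow is not required to start near any model.

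Given a center $(x_0,t_0)$, write $\Sigma_{t_0-\e^{-\tau}}$ in normal coordinates at $x_0$ and dilate by $\e^{\tau/2}$. Let $\nu_\tau$ be the area measure of this rescaled surface.\footnote{Before dilating, we multiply the measure by a fixed cutoff supported in the coordinate ball; see Section \ref{s:flow}. Tangent spaces at nearby centers are identified by parallel transport.} For measures on $\RR^4$, set
\begin{align*}
\rho=\frac{1}{4\pi}\,\e^{-\frac{|x|^2}{4}}\,,\qquad F(\nu)=\int\rho\,d\nu\,,\qquad
d(\nu,\nu')=\sup_{|\zeta|,\,|D\zeta|\le 1}\ \int\zeta\,\rho\,d(\nu-\nu')\,.
\end{align*}
Under a uniform bound on area ratios, $d$ metrizes weak convergence. Define the modulus $\Psi(s)=1/\log(2+1/s)$, with $\Psi(0)=0$.

\begin{Thm}\label{t:eff}
If (L) or (S) holds, then there is a constant $C$ so that for every center $(x_0,t_0)$ and all $0\le\tau_1<\tau_2$ at which $\nu_\tau$ is defined
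\begin{align}
d(\nu_{\tau_1},\nu_{\tau_2})\le C\,\Psi\left(|F(\nu_{\tau_1})-F(\nu_{\tau_2})|+\e^{-\tau_1/2}\right).
\end{align}
For the center $(x_0,T)$, we have $d(\nu_\tau,\cC)=O(1/\log\tau)$ as $\tau\to\infty$.
\end{Thm}

This gives the analog of the moving center theorem of \cite{CM2} at every singularity:

\begin{Cor}\label{c:moving}
Suppose that $(x_i,t_i)\to(x_0,T)$, $\lambda_i\to0$, and $\lambda_i^{-1}(\Sigma_{t_i-\lambda_i^2}-x_i)$ converges as a measure to $\nu$. If $F(\nu)=F(\cC)$, then $\nu=\cC$.
\end{Cor}

The next corollary describes the current $\Sigma_T=\lim_{t\to T}\Sigma_t$. Its second part is in \cite{LSS1} for the pairs of planes considered there.

\begin{Cor}\label{c:final}
The current $\Sigma_T$ has a unique tangent cone at $x_0$, and this cone is supported in $\cC$. If the planes of $\cC$ have multiplicity one and are pairwise transverse, then the flow converges smoothly in a punctured neighborhood of $x_0$, and near $x_0$ the limit is a union of $C^1$ discs, one tangent to each plane.
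\end{Cor}

The argument also applies to ancient flows; cf. \cite{LLS,LSS2}.

\begin{Thm}\label{t:ancient}
Let $\Sigma_t\subset\CC^2$, $t<0$, be a properly immersed oriented MCF with uniformly bounded area ratios. If it is Lagrangian with uniformly bounded Lagrangian angle, or symplectic with $\inf\cos\alpha>0$, then its blow down is unique and is a finite union of planes with multiplicities.
\end{Thm}

All of these follow from an inequality for a single surface. The rescaled flow moves with velocity
\begin{align*}
\phi=H+\tfrac12\,x^\perp\,,
\end{align*}
which is the negative gradient of $F$. We write $\|\cdot\|$ for the $L^2$ norm on the surface with weight $\rho$.

\begin{Thm}\label{t:loj}
Given $\Lambda\ge1$, there exist $C,\delta_0>0$ with the following property. Let $\Sigma\subset\CC^2$ be a properly immersed oriented surface with $\Area(\Sigma\cap B_s)\le\Lambda s^2$ for all $s$. Suppose that $\Sigma$ is Lagrangian with angle $|\theta|\le\Lambda$, or that $\cos\alpha\ge1/\Lambda$. If $0<\delta\le\delta_0$ and $\|\phi\|\le\delta$, then
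\begin{align}\label{e:loj}
\dist(F(\Sigma),\ZZ)\le C\,\frac{\delta}{|\log\delta|^2}\,.
\end{align}
\end{Thm}

The right side of \eqref{e:loj} is optimal; see Subsection \ref{s:sharp}. In particular, an inequality of the usual type, \cite{Si,CM1}, with a power of $\delta$ greater than one, is false in this class.

The proof does not linearize at a cone. It uses a conservation law for the Gauss map, together with the fact that almost conical surfaces with slowly varying Gauss map meet a sphere in curves that are almost Hopf circles. The second step is special to surfaces, and we do not address Lagrangians of higher dimension.

\section{Model case}\label{s:model}

This section introduces the two main tools in flat space and explains what they say when $\phi=0$.

\subsection{A conservation law}

Choose orthogonal complex structures $I_1,I_2,I_3$ on $\RR^4$ with $I_1I_2=I_3=I$. We identify a vector $U\in\RR^3$ with $\sum_a U_aI_a$, so that $UV=-\langle U,V\rangle+U\times V$.

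Let $\Sigma$ be an oriented surface with positive orthonormal frame $e_1,e_2$. Its \emph{Gauss map} $J=(J_1,J_2,J_3)$ is given by $J_a=\langle I_ae_1,e_2\rangle$. The vectors $I_ae_1$ are an orthonormal basis for $e_1^\perp$, so $|J|=1$ and $Je_1=e_2$. Thus $J$ is a complex structure that rotates the tangent plane by $\pi/2$, and $J_3=\cos\alpha$.

We use $\nabla$ for the gradient on $\Sigma$ and $D$ for the ambient derivative. Let $\sigma_a$ be the vector field on $\Sigma$ dual to the $a$-th component of $J\times dJ$. For instance, $\sigma_3=J_1\nabla J_2-J_2\nabla J_1$. The next lemma is a weighted form of the Ruh--Vilms theorem, \cite{RV}, written as a conservation law.

\begin{Lem}\label{l:cons}
We have $|H|\le\sqrt2\,|\nabla J|$ and
\begin{align}\label{e:HJ}
-(I_aH)^T=\sigma_a-J\,\nabla J_a\,.
\end{align}
If $\zeta$ is a Lipschitz function with compact support on $\Sigma$, then
\begin{align}\label{e:cons}
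\int\langle\sigma_a,\nabla\zeta\rangle\,\rho=-\int\left(\tfrac12\,\zeta\,\langle\phi,I_ax\rangle+\langle I_a\phi,\nabla\zeta\rangle\right)\rho\,.
\end{align}
\end{Lem}

\begin{proof}
Let $A$ be the second fundamental form. Rotation by $\pi/2$ is parallel on $\Sigma$, so $(D_XJ)Y=A(X,JY)-JA(X,Y)$ for tangent vectors $X,Y$. Hence
\begin{align}\label{e:He}
(J\,D_{e_1}J+D_{e_2}J)\,e_1=(JA_{12}+A_{11})+(A_{22}-JA_{12})=H\,.
\end{align}
This bounds $|H|$. Since $J\,D_{e_1}J=J\times D_{e_1}J$, the inner product of \eqref{e:He} with $I_ae_1$ is
\begin{align*}
\langle H,I_ae_1\rangle=\langle\sigma_a,e_1\rangle+\langle\nabla J_a,Je_1\rangle\,.
\end{align*}
The unit vector $e_1$ is arbitrary, so \eqref{e:HJ} follows.

Now write $x=x^T+2\phi-2H$. Using \eqref{e:HJ}, $(I_ax^T)^T=J_a\,Jx^T$ and $\nabla\rho=-\frac12\rho\,x^T$, we get
\begin{align}\label{e:split}
\rho\,\sigma_a=\tfrac12\,\rho\,(I_ax)^T-\rho\,(I_a\phi)^T+J\,\nabla(\rho\,J_a)\,.
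\end{align}
The last term is a rotated gradient and has no divergence. Since $\dv_\Sigma(I_ax)=0$ and $\langle x,I_ax\rangle=0$, we also have
\begin{align}\label{e:killing}
\dv\left(\rho\,(I_ax)^T\right)=\rho\,\langle H-\tfrac12x^T,I_ax\rangle=\rho\,\langle\phi,I_ax\rangle\,.
\end{align}
Pairing \eqref{e:split} with $\nabla\zeta$ and integrating by parts gives \eqref{e:cons}.
\end{proof}

Under either of our hypotheses, \eqref{e:cons} becomes a scalar elliptic equation for a bounded function. On a Lagrangian, $J_3=0$ and $\sigma_3=\nabla\theta$. On a symplectic surface,
\begin{align}\label{e:gnom}
\sigma_1=J_3^2\,\nabla(-J_2/J_3)\qquad\text{and}\qquad\sigma_2=J_3^2\,\nabla(J_1/J_3)\,.
\end{align}
If $\phi=0$, then testing the equation against the function itself shows that $J$ is locally constant. Thus $H=x^\perp=0$ and $\Sigma$ is a cone. This is the static form of the arguments in \cite{Wa,CL1,N1}. The link of the cone then solves the first order equation $c'=Jc$, so it consists of Hopf circles and $F(\Sigma)$ is an integer.

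\subsection{Almost Hopf circles}

The last step is stable, with a quadratic error. The idea of treating a link one closed curve at a time comes from White's theorem on two dimensional minimizing currents, \cite{W1}; cf. \cite{PR}.

\begin{Lem}\label{l:hopf}
Let $c:[0,\ell]\to\mathbf{S}^3$ be a closed unit speed curve and $J_0$ a constant orthogonal complex structure. If $E=\int_0^\ell|c'-J_0c|^2$, then
\begin{align}
|c(t)-\e^{tJ_0}c(0)|^2\le\ell\,E\qquad\text{and}\qquad\dist(\ell,2\pi\ZZ)\le\pi\,(1+\ell)\,E\,.
\end{align}
\end{Lem}

\begin{proof}
Set $v(t)=\e^{-tJ_0}c(t)$. Then $|v'|=|c'-J_0c|$, so $(\int|v'|)^2\le\ell E$. This gives the first claim. For the second we may assume that $\ell E\le1$. The curve is closed, so $v(\ell)=\e^{-\ell J_0}v(0)$ and $\cos\ell=\langle v(\ell),v(0)\rangle\ge\frac12$.

Both $c'$ and $J_0c$ are unit vectors, so
\begin{align*}
\langle v',J_0v\rangle=\langle c'-J_0c,J_0c\rangle=-\tfrac12\,|c'-J_0c|^2\,.
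\end{align*}
Therefore,
\begin{align*}
-\sin\ell=\int_0^\ell\langle v',J_0v(0)\rangle=-\frac E2-\int_0^\ell\langle v',J_0(v-v(0))\rangle\,.
\end{align*}
It follows that $|\sin\ell|\le(\frac12+\ell)E$. As $\cos\ell>0$, we have $\dist(\ell,2\pi\ZZ)\le\frac\pi2|\sin\ell|$.
\end{proof}

\section{An effective length bound}

The inequality \eqref{e:loj} is strong enough to bound the length of a gradient flow line, since $\sum j^{-2}$ converges. The following version of the \L ojasiewicz argument, cf. \cite{K}, takes the place of the discrete estimate in \cite{CM2}. As in that paper, the function is allowed to pass through critical values.

\begin{Pro}\label{p:length}
Given $K$ and $\delta_0\in(0,\frac12)$, there exists $C$ so that the following holds. Let $f:[\tau_1,\tau_2]\to[0,K]$ be absolutely continuous and $\delta\ge0$ measurable. Suppose that almost everywhere
\begin{enumerate}
\item $f'\le-\frac12\delta^2$, and
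\item $\dist(f,\ZZ)\le K\,\delta\,|\log\delta|^{-2}$ if $0<\delta\le\delta_0$.
\end{enumerate}
Then $\int_{\tau_1}^{\tau_2}(\delta+\delta^2)\le C\,\Psi(f(\tau_1)-f(\tau_2))$.
\end{Pro}

\begin{proof}
Set $b=f(\tau_1)-f(\tau_2)\le K$. By (1), $\int\delta^2\le2b\le C\,\Psi(b)$, and we may assume that $b>0$. Let $m$ be the least integer with $2^m\ge\delta_0^{-1}+b^{-1/2}$. The times where $\delta>2^{-m}$ contribute at most $2^{m+1}b\le C\sqrt b$ to $\int\delta$.

For $j\ge m$, let $S_j$ be the set where $2^{-j-1}<\delta\le2^{-j}$. By (2), the values of $f$ on $S_j$ lie in a set of measure at most $C\,2^{-j}j^{-2}$. Since $f$ is monotone, this also bounds $\int_{S_j}|f'|$. Hence
\begin{align*}
\int_{S_j}\delta\le2^{j+2}\int_{S_j}|f'|\le C\,j^{-2}\,.
\end{align*}
Summing over $j$ gives $\int\delta\le C\sqrt b+C/m\le C\,\Psi(b)$.
\end{proof}

\section{The \L ojasiewicz inequality}\label{s:loj}

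We will prove a local form of Theorem \ref{t:loj} that applies in $M$. Fix $x_0\in M$ and $\Lambda\ge1$. Given a small $\delta>0$, set
\begin{align*}
L=|\log\delta|\,.
\end{align*}
Multiply the metric of $M$ by $\lambda^{-2}$, where $0<\lambda\le\delta^2$. Everything in this section refers to the rescaled metric. Balls are centered at $x_0$, $r$ is the distance to $x_0$, and $x=r\,Dr$ is the position vector in normal coordinates. This defines $\rho$ and $\phi$.

\begin{Thm}\label{t:local}
There exist $C,\delta_0>0$, depending only on $M$ and $\Lambda$, so that the following holds for $\delta\le\delta_0$. Let $\Sigma$ be an oriented surface, properly immersed in $B_{L+1}$, with $\|\phi\|\le\delta$ and $\Area(\Sigma\cap B_s)\le\Lambda s^2$ for all $s$. Suppose that either
\begin{enumerate}
\item[(L$'$)] $\Sigma$ is Lagrangian and $|H-I\nabla\theta|\le\Lambda\,\delta^2$ for a smooth function with $|\theta|\le\Lambda$, or
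\item[(S$'$)] $\cos\alpha\ge1/\Lambda$.
\end{enumerate}
Then $\dist\left(\int_\Sigma\rho\,,\ZZ\right)\le C\,\delta\,L^{-2}$.
\end{Thm}

This contains Theorem \ref{t:loj}, since the area bound makes the contribution to $F$ from outside $B_L$ smaller than $\delta^2$.

In the proof, constants depend only on $M$ and $\Lambda$, and $\delta$ is as small as needed. Fix a radial cutoff $\chi$ with compact support in $B_{L+1}$ so that $0\le\chi\le1$, $\chi=1$ on $B_L$ and $|D\chi|\le2$. The area bound gives
\begin{align}\label{e:tails}
\int(1+r)^2\rho\le C\,,\qquad\int_{\Sigma\setminus B_L}\rho\le\delta^5\,,\qquad\|\nabla\chi\|\le\delta^2\,.
\end{align}

\subsection{The equation for the Gauss map}

Choose $I_1,I_2,I_3=I$ at $x_0$ and extend them by parallel transport along radial geodesics. This defines $J$ and $\sigma_a$ as before. In normal coordinates, the metric and the $I_a$ differ from their values at $x_0$ by $O(\lambda^2r^2)$, which is at most $\delta^2$ on $B_{L+1}$. Similarly,
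\begin{align}\label{e:flat}
|Dx-\mathrm{Id}|+|DI_a|\le\delta^2\qquad\text{on }B_{L+1}\,.
\end{align}

The proof of Lemma \ref{l:cons} used flatness twice. First, $D_XJ$ now differs from $\sum_a dJ_a(X)I_a$ by $O(\delta^2|X|)$. This adds $O(\delta^2)$ to \eqref{e:HJ} and to the bound for $|H|$, and it adds $O(\delta^2\rho)$ to \eqref{e:split}. Second, $\dv_\Sigma(I_ax)=O(\delta^2(1+r))$, which adds $O(\delta^2(1+r)\rho)$ to \eqref{e:killing}.

In case (L$'$), let $w=1$ and let $\mathcal U$ consist of the function $\theta$. Then $\nabla\theta=\sigma_3+O(\delta^2)$ and $|\nabla J|=|\sigma_3|$. In case (S$'$), let $w=J_3^2$ and let $\mathcal U$ consist of the two functions $-J_2/J_3$ and $J_1/J_3$ from \eqref{e:gnom}. Here $J$ is recovered from these functions by radial projection to the unit sphere, which decreases lengths. Thus, in both cases, $\Lambda^{-2}\le w\le1$, each $u\in\mathcal U$ has $|u|\le\Lambda$, and
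\begin{align}\label{e:ptwise}
|\nabla J|+|H|+|x^\perp|\le C\,\Big(\sum_{u\in\mathcal U}|\nabla u|+|\phi|+\delta^2\Big)\,.
\end{align}
Moreover, \eqref{e:cons} with its error terms, \eqref{e:tails} and the Cauchy--Schwarz inequality give for each $u\in\mathcal U$
\begin{align}\label{e:weak}
\left|\int w\,\langle\nabla u,\nabla\zeta\rangle\,\rho\right|&\le C\int(|\phi|+\delta^2)\left((1+r)\,|\zeta|+|\nabla\zeta|\right)\rho\notag\\
&\le C\,\delta\left(\sup|\zeta|+\|\nabla\zeta\|\right).
\end{align}

The next lemma bounds the energy of $u$ by a multiple of $\delta$. It also shows that much less than this can come from a small set of values of $u$.

\begin{Lem}\label{l:energy}
For each $u\in\mathcal U$,
\begin{align}\label{e:total}
\int\chi^2\left(|\nabla u|^2+|\nabla J|^2+|H|^2+|x^\perp|^2\right)\rho\le C\,\delta\,.
\end{align}
If $E\subset\RR$ is a finite union of bounded intervals, with measure $|E|$, then
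\begin{align}\label{e:levels}
\int_{\{u\in E\}}\chi^2\,|\nabla u|^2\,\rho\le C\left(\delta\,|E|+\delta^2\right).
\end{align}
\end{Lem}

\begin{proof}
Taking $\zeta=\chi^2u$ in \eqref{e:weak} and using \eqref{e:tails} gives
\begin{align*}
\Lambda^{-2}\,\|\chi\nabla u\|^2\le2\Lambda\,\|\nabla\chi\|\,\|\chi\nabla u\|+C\,\delta\,(1+\|\chi\nabla u\|)\le C\,\delta\,(1+\|\chi\nabla u\|)\,.
\end{align*}
Thus $\|\chi\nabla u\|^2\le C\delta$, and \eqref{e:total} follows from \eqref{e:ptwise}.

Next, take $\zeta=\chi^2h(u)$, where $h(t)=|E\cap(-\infty,t)|$. Then $0\le h\le|E|$ and $h'$ is the characteristic function of $E$. If $m^2$ denotes the left side of \eqref{e:levels}, then
\begin{align*}
\Lambda^{-2}\,m^2\le2\,|E|\,\|\nabla\chi\|\,\|\chi\nabla u\|+C\,\delta\,(|E|+m)\le C\,\delta\,(|E|+m)\,.
\end{align*}
This gives \eqref{e:levels}.
\end{proof}

\subsection{An improved bound on a large ball}

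On its own, \eqref{e:total} would only lead to $\dist(F,\ZZ)\le C\delta$, which does not bound the length of the flow. We will do better on a ball of radius comparable to
\begin{align*}
R=\sqrt L\,.
\end{align*}
There is no uniform Poincar\'e inequality on $\Sigma$, which may have many sheets joined by small necks. We use instead the Michael--Simon inequality, \cite{MS}: If $v\ge0$ is Lipschitz with compact support on $\Sigma$, then\footnote{Embed $M$ isometrically in Euclidean space. After rescaling, the Euclidean mean curvature of $\Sigma$ is at most $|H|+C\lambda\le|H|+1$.}
\begin{align}\label{e:MS}
\int v^2\le C\left(\int|\nabla v|+(1+|H|)\,v\right)^2.
\end{align}
A finite De Giorgi iteration then shows that, away from a negligible part of $\Sigma$, the function $u$ takes few values.

\begin{Lem}\label{l:range}
For each $u\in\mathcal U$, there is a finite union of intervals $E_u$ with
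\begin{align}
|E_u|\le C\,L\,\delta^{1/8}\qquad\text{and}\qquad\Area\left(\Sigma\cap B_{R/2}\cap\{u\notin E_u\}\right)\le\delta^2\,.
\end{align}
\end{Lem}

\begin{proof}
On $B_R$ we have $4\pi\rho\ge\delta^{1/4}$, so \eqref{e:total} gives the unweighted bound
\begin{align}\label{e:unw}
\int_{\Sigma\cap B_R}\left(|\nabla u|^2+|H|^2\right)\le C\,\delta^{3/4}\,.
\end{align}
Set $\eta=\delta^{1/4}$. For each $t\in\eta\,\ZZ$ with $|t|\le\Lambda+1$ and each $j=0,\dots,20$, define
\begin{align*}
S_j(t)=\Sigma\cap B_{R-j}\cap\{|u-t|<(21-j)\,\eta\}\,,\qquad a_j(t)=\Area(S_j(t))\,.
\end{align*}
A product of piecewise linear functions of $r$ and $u$ gives a function $0\le v\le1$ that is one on $S_{j+1}(t)$, vanishes off $S_j(t)$, and has $|\nabla v|\le1+|\nabla u|/\eta$. By \eqref{e:MS}, the Cauchy--Schwarz inequality and \eqref{e:unw},
\begin{align}\label{e:iter}
a_{j+1}\le C\,a_j\int_{S_j}\left(1+|H|^2+\eta^{-2}|\nabla u|^2\right)\le C\,a_j\left(a_j+\delta^{1/4}\right).
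\end{align}

Call $t$ \emph{heavy} if $a_0(t)>\delta^{1/8}$, and let $E_u$ be the union of the intervals $(t-\eta,t+\eta)$ over the heavy $t$. Each point lies in at most $42$ of the sets $S_0(t)$, and $\Area(\Sigma\cap B_R)\le\Lambda L$. Hence there are at most $42\Lambda L\delta^{-1/8}$ heavy values. This bounds $|E_u|$.

If $t$ is not heavy, then \eqref{e:iter} gives $a_{j+1}\le C\delta^{1/8}a_j$, so $a_{20}(t)\le C\delta^{21/8}$. There are at most $C\delta^{-1/4}$ such $t$, and their sets $S_{20}(t)$ cover $\Sigma\cap B_{R/2}\cap\{u\notin E_u\}$. The area of this set is therefore at most $C\delta^{19/8}\le\delta^2$.
\end{proof}

\begin{Cor}\label{c:core}
We have
\begin{align}\label{e:core}
\int_{\Sigma\cap B_{R/2}}|x^\perp|^2\,\rho+\left(\int_{\Sigma\cap B_2}|\nabla J|\right)^2\le C\,\delta^{10/9}\,.
\end{align}
\end{Cor}

\begin{proof}
Let $G$ be the part of $\Sigma\cap B_{R/2}$ where $u\in E_u$ for every $u\in\mathcal U$, and let $Z$ be the rest of $\Sigma\cap B_{R/2}$. By \eqref{e:ptwise}, \eqref{e:levels} and Lemma \ref{l:range},
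\begin{align*}
\int_G\left(|x^\perp|^2+|\nabla J|^2\right)\rho\le C\,L\,\delta^{9/8}\le C\,\delta^{10/9}\,.
\end{align*}
This controls the contribution of $G$ to both terms in \eqref{e:core}. The set $Z$ has area at most $2\delta^2$. Thus $\int_Z|x^\perp|^2\rho\le C\delta^2$, since $r^2\rho$ is bounded. Finally, $(\int_{Z\cap B_2}|\nabla J|)^2\le C\delta^3$ by \eqref{e:total} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The proof of the inequality}

\begin{proof}[Proof of Theorem \ref{t:local}]
We will find a slice whose normalized length is almost an integer and then compare this length with $F$.

\vskip1mm
\noindent{\bf Step 1}: \emph{A good slice.} By Sard's theorem, the coarea formula and \eqref{e:core}, there is a regular value $s\in(1,2)$ of $r$ so that $\Gamma=\Sigma\cap\partial B_s$ satisfies
\begin{align}\label{e:slice}
\Length(\Gamma)\le C\qquad\text{and}\qquad\int_\Gamma|x^\perp|^2+\left(\int_\Gamma|\nabla J|\right)^2\le C\,\delta^{10/9}\,.
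\end{align}
The slice is a finite union of immersed closed curves $\gamma$, with unit tangent
\begin{align*}
\frac{Jx^T}{|x^T|}=\frac{Jx}{s}+O(|x^\perp|)\,.
\end{align*}

In normal coordinates, $c_\gamma=\gamma/s$ is a curve in the unit sphere. Parametrize it by Euclidean arclength and call its length $\ell_\gamma$. Choose $p\in\gamma$ and let $J_\gamma=\sum_aJ_a(p)\,I_a(x_0)$. Along $\gamma$, we have $|J-J_\gamma|\le C\int_\Gamma|\nabla J|+C\delta^2$. Hence \eqref{e:slice} and Lemma \ref{l:hopf} give
\begin{align}\label{e:circles}
\sum_\gamma\dist(\ell_\gamma,2\pi\ZZ)\le C\sum_\gamma\int|c_\gamma'-J_\gamma c_\gamma|^2\le C\,\delta^{10/9}\,.
\end{align}
The constant depends on the total length, but not on the number of curves. Since $|x^T|=s+O(|x^\perp|^2)$ and $\Length(\Gamma)=s\sum\ell_\gamma+O(\delta^2)$, we conclude that
\begin{align}\label{e:N}
N:=\frac{1}{2\pi s^2}\int_\Gamma|x^T|\qquad\text{satisfies}\qquad\dist(N,\ZZ)\le C\,\delta^{10/9}\,.
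\end{align}

\vskip1mm
\noindent{\bf Step 2}: \emph{Comparison with $F$.} Define a radial function $h$ by
\begin{align*}
h=\frac{2\,(\rho(0)-\rho)}{r^2}\quad\text{for }r<s\,,\qquad\qquad h=-\frac{2\rho}{r^2}\quad\text{for }r>s\,.
\end{align*}
It is smooth at $x_0$, solves $2h+rh'=\rho$ on both sides of $s$, and drops by $1/(2\pi s^2)$ at $s$. Using \eqref{e:flat} and $H=\phi-\frac12x^\perp$, we get away from $\Gamma$ that
\begin{align*}
\dv(h\,x^T)=\rho-q\,|x^\perp|^2+h\,\langle\phi,x^\perp\rangle+O(\delta^2|h|)\,,\qquad\text{where }q=\frac{h'}{r}+\frac h2\,.
\end{align*}
We have $|h|+|q|\le C\rho$. The leading terms of $q$ cancel for $r>s$, leaving
\begin{align}\label{e:q}
q=\frac{4\rho}{r^4}\,.
\end{align}

Apply the divergence theorem to $\chi^2h\,x^T$ on the two sides of $\Gamma$. The boundary terms add up to $N$, and \eqref{e:tails} controls the effect of the cutoff. This gives
\begin{align}\label{e:mass}
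\int_\Sigma\rho=N+\int\chi^2\,q\,|x^\perp|^2-\int\chi^2\,h\,\langle\phi,x^\perp\rangle+O(\delta^2)\,.
\end{align}
The last integral is $O(\delta^{3/2})$ by \eqref{e:total}. For the one before it, use \eqref{e:core} inside $B_{R/2}$, and use \eqref{e:q} and \eqref{e:total} outside:
\begin{align*}
\int\chi^2\,|q|\,|x^\perp|^2\le C\,\delta^{10/9}+C\,\delta\,R^{-4}\le C\,\delta\,L^{-2}\,.
\end{align*}
The theorem now follows from \eqref{e:N} and \eqref{e:mass}.
\end{proof}

The same slices identify the limits as $\delta\to0$.

\begin{Lem}\label{l:planes}
Suppose that $\Sigma_i$ satisfy the hypotheses of Theorem \ref{t:local} with $\delta_i\to0$ and that their area measures converge in normal coordinates. Then the limit is a finite union of planes through the origin with integer multiplicities.
\end{Lem}

\begin{proof}
Let $\Gamma_i\subset\partial B_{s_i}$ be the slices from Step 1. By \eqref{e:circles}, the curves $c_\gamma$ with $\ell_\gamma<\pi$ have total length going to zero. The number of other curves is bounded. By \eqref{e:circles} and Lemma \ref{l:hopf}, along a subsequence they converge to multiply covered great circles.

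Let $\psi$ be smooth on $\RR^4\setminus\{0\}$ and homogeneous of degree zero, and let $k\in C_c^\infty(0,\infty)$. Define $h$ by $r^2h=\int_0^r t\,k(t)\,dt$ for $r<s_i$ and $r^2h=-\int_r^\infty t\,k(t)\,dt$ for $r>s_i$. Then $h$ is supported in a fixed annulus, and there
\begin{align*}
\dv(\psi\,h\,x^T)=\psi\,k+O(|x^\perp|+|H|+\delta_i^2)\,.
\end{align*}
By the divergence theorem and \eqref{e:total},
\begin{align*}
\int_{\Sigma_i}\psi\,k=\left(\int_0^\infty t\,k(t)\,dt\right)\frac1{s_i}\int_{\Gamma_i}\psi+o(1)\,.
\end{align*}
The area bound rules out mass at the origin, so the limit is the cone over the great circles.
\end{proof}

\subsection{Sharpness}\label{s:sharp}

The following example is suggested by the cusps of curve shortening flow, cf. \cite{AV}. Let $P$ be large and set $b=P\,\e^{-P^2/4}$. Take a shrinking curve in $\CC$, \cite{AL}, on which $|z|$ has maximum $P$. Along it, $|z^\perp|=b\,\e^{|z|^2/4}$ and the curvature is $\frac12|z^\perp|$. Follow the curve from a farthest point, in both directions, until it has crossed the disc $\{|z|<3\}$ once. In this disc, each branch is $O(b)$ close in $C^2$ to a line through the origin. Bend the branch onto that line inside the disc and continue along the line to infinity.

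The resulting curve has total curvature bounded independently of $P$. Indeed, in the variable $y=|z^\perp|/|z|$, the part outside the disc contributes at most $C\int_0^1(1-y^2)^{-1/2}dy$. Its product with $\RR$ is therefore a Lagrangian $\Sigma\subset\CC^2$ with bounded angle and bounded area ratios. Moreover, $\phi$ is supported in $\{|z|\le3\}$, where $|\phi|+|x^\perp|+|\nabla J|\le Cb$. Thus we can take $\delta=Cb$.

In flat space, \eqref{e:mass} holds with $\chi=1$ and no error term. Lemma \ref{l:hopf} gives $N=2+O(b^2)$, so
\begin{align*}
F(\Sigma)-2=\int_{\Sigma\setminus B_s}\frac{4\,|x^\perp|^2}{r^4}\,\rho+O(b^2)\,.
\end{align*}
The region where $|z|\ge P-1/P$ contributes at least $c\,b\,P^{-4}$ to the integral. Since $P^2$ is comparable to $|\log b|$ and $F(\Sigma)\to2$ as $P\to\infty$, we get $\dist(F(\Sigma),\ZZ)\ge c\,\delta\,|\log\delta|^{-2}$.

\section{Applications to mean curvature flow}\label{s:flow}

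\subsection{The rescaled flow}

We first check that the hypotheses of Theorem \ref{t:local} hold with one $\Lambda$ for all $t<T$. The monotonicity formula, \cite{H}, cf. \cite{W2}, bounds the area ratios at all centers and scales.

In case (S), $(\partial_t-\Delta)\cos\alpha\ge-C\cos\alpha$ as long as $\cos\alpha>0$, by \cite{CL1,Wa}. Hence $\cos\alpha$ has a positive lower bound on $[0,T)$. In case (L), the surfaces stay Lagrangian and $H=I\nabla\theta$, where $\theta$ solves $\partial_t\theta=\Delta\theta+\kappa\,\theta$ and $\kappa$ is the Einstein constant; see \cite{Sm}. Hence $\theta$ is bounded on $[0,T)$. All of these bounds are scale invariant.

Fix $r_0>0$ below the injectivity radius of $M$. Let $\xi$ be a smooth function with values in $[0,1]$ that is one on $[0,r_0/2]$ and zero on $[r_0,\infty)$. Given a center $(x_0,t_0)$ and $\tau\ge0$, set $\lambda=\e^{-\tau/2}$. The measure $\nu_\tau$ of the introduction is $\xi^2(\lambda r)$ times the area measure of the rescaled surface. Define
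\begin{align}
\delta^2(\tau)=\int|\phi|^2\rho\,d\nu_\tau+\e^{-\tau/2}\qquad\text{and}\qquad f(\tau)=F(\nu_\tau)+C_0\,\e^{-\tau/2}\,.
\end{align}

\begin{Lem}\label{l:flow}
If $C_0$ is large, then $f$ and $\delta$ satisfy the hypotheses of Proposition \ref{p:length}, with constants independent of the center. Moreover,
\begin{align}\label{e:length}
d(\nu_{\tau_1},\nu_{\tau_2})\le C\int_{\tau_1}^{\tau_2}(\delta+\delta^2)\le C\,\Psi\left(f(\tau_1)-f(\tau_2)\right).
\end{align}
\end{Lem}

\begin{proof}
In the dilated normal coordinates, the surface moves with normal velocity $\phi$, and the $\tau$ derivative of the metric is $O(\lambda^2r^2)$. The cutoff $\Xi=\xi^2(\lambda r)$ satisfies
\begin{align*}
|\partial_\tau\Xi|\le C\lambda^2r^2\qquad\text{and}\qquad|\langle D\Xi,\phi\rangle|\le\tfrac12\,\Xi\,|\phi|^2+C\lambda^2\,.
\end{align*}
Let $\zeta$ be a function on $\RR^4$ with $|\zeta|,|D\zeta|\le1$. Since $D\rho=-\frac12\rho\,x$, the first variation formula gives
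\begin{align*}
\frac{d}{d\tau}\int\zeta\,\rho\,d\nu_\tau=\int\left(-\zeta\,\Xi\,|\phi|^2+\Xi\,\langle D\zeta,\phi\rangle+\zeta\,\langle D\Xi,\phi\rangle+O(\lambda^2r^2)\right)\rho\,.
\end{align*}
By the area bound, the right side is at most $C(\delta+\delta^2)$ in absolute value. This is the first inequality in \eqref{e:length}. Taking $\zeta=1$ gives
\begin{align*}
\frac{d}{d\tau}F(\nu_\tau)\le-\frac12\int|\phi|^2\rho\,d\nu_\tau+C\,\e^{-\tau}\,,
\end{align*}
so $f'\le-\frac12\delta^2$ if $C_0$ is large. The area bound also shows that $f$ is bounded.

By definition, $\lambda\le\delta^2$. When $\delta$ is small, it follows that $\Xi=1$ on $B_{L+1}$ and that Theorem \ref{t:local} applies to the part of the surface in this ball. The Gaussian area of that part differs from $f$ by $O(\delta^2)$. This verifies (2) in Proposition \ref{p:length}, which then gives the second inequality in \eqref{e:length}.
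\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:eff}]
The first claim in Theorem \ref{t:eff} follows from \eqref{e:length}. Now take the center $(x_0,T)$. The function $f$ decreases to a limit $\Theta$, so \eqref{e:length} shows that $\nu_\tau$ converges as $\tau\to\infty$ to a measure $\cC$ with $F(\cC)=\Theta$. Since $\delta$ is integrable, it goes to zero along a sequence of times. By Lemma \ref{l:planes}, $\cC$ is a finite union of planes with multiplicities. In particular, $\Theta\in\ZZ$.

For each $t<0$, the surface $\lambda^{-1}(\Sigma_{T+\lambda^2t}-x_0)$ is $\sqrt{-t}$ times the rescaled surface at $\tau=-\log(-\lambda^2t)$. It therefore converges to $\cC$ as $\lambda\to0$. This proves Theorem \ref{t:main}.

For large $\tau$, we have $f-\Theta=\dist(f,\ZZ)\le C\delta$. Hence $(f-\Theta)'\le-c\,(f-\Theta)^2$, and so $f-\Theta=O(1/\tau)$. Letting $\tau_2\to\infty$ in \eqref{e:length} gives $d(\nu_\tau,\cC)=O(1/\log\tau)$.
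\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ancient}]
Let $\nu_\tau$ be the area measure of $\e^{\tau/2}\,\Sigma_{-\e^{-\tau}}$ for $\tau\in\RR$, with no cutoff. Set $f=F(\nu_\tau)$ and $\delta=\|\phi\|$. Because the area ratios are bounded, Huisken's formula
\begin{align*}
\frac{d}{d\tau}\int\zeta\,\rho\,d\nu_\tau=\int\left(\langle D\zeta,\phi\rangle-\zeta\,|\phi|^2\right)\rho\,d\nu_\tau
\end{align*}
holds in integrated form when $|\zeta|,|D\zeta|\le1$. Together with Theorem \ref{t:loj} and Proposition \ref{p:length}, it gives \eqref{e:length} for all $\tau_1<\tau_2$. As $f$ is bounded and monotone, $\nu_\tau$ converges when $\tau\to-\infty$. Lemma \ref{l:planes} shows that the limit is a union of planes.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{c:moving}]
We follow the argument for cylinders in \cite{CM2}. Let $\nu^i_\tau$ and $f_i$ be defined using the center $(x_i,t_i)$, and let $\nu_\tau$ and $f$ be defined using $(x_0,T)$. Set $\tau_i=-2\log\lambda_i$. By assumption, $\nu^i_{\tau_i}\to\nu$ and $f_i(\tau_i)\to F(\cC)$.

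For each fixed large $\tau$, the flow is smooth near time $T-\e^{-\tau}$, so $\nu^i_\tau\to\nu_\tau$ and $f_i(\tau)\to f(\tau)$. Applying \eqref{e:length} on $[\tau,\tau_i]$ and letting $i\to\infty$ gives
\begin{align*}
d(\nu_\tau,\nu)\le C\,\Psi\left(f(\tau)-F(\cC)\right).
\end{align*}
Letting $\tau\to\infty$, we get $\nu=\cC$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:final}]
The current $\Sigma_T$ exists because $\int_0^T\int|H|<\infty$. Let $\beta$ be a smooth two-form with compact support in $\RR^4$. The $\tau$ derivative of its integral over the rescaled surface is $\int\iota_\phi\,d\beta=O(\delta)$, which is integrable. Thus the rescaled surfaces converge to a current $\vec\cC$ supported in $\cC$. By \eqref{e:total}, the integral $\int\iota_x\,d\beta=\int\iota_{x^\perp}d\beta$ goes to zero along a sequence of times, so $\vec\cC$ is dilation invariant.

Set $\Sigma^\lambda_t=\lambda^{-1}(\Sigma_{T+\lambda^2t}-x_0)$. The area bound and the evolution of area give uniform local bounds for $\int_{-1}^0\int_{\Sigma^\lambda_t}|H|^2$. For $\epsilon\in(0,1)$, it follows that
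\begin{align*}
\left|\Sigma^\lambda_0(\beta)-\Sigma^\lambda_{-\epsilon}(\beta)\right|\le C\int_{-\epsilon}^0\int_{\Sigma^\lambda_t\cap\operatorname{spt}\beta}|H|\le C\sqrt\epsilon\,.
\end{align*}
Since $\Sigma^\lambda_{-\epsilon}\to\vec\cC$ as $\lambda\to0$ for each $\epsilon$, we get $\Sigma^\lambda_0\to\vec\cC$. This is the first claim.

Suppose now that the planes have multiplicity one and meet only at the origin. For small $\lambda$, the Gaussian density ratios of $\Sigma^\lambda_t$ at a fixed small scale are at most $1+o(1)$ at all centers in $\{\frac14\le|x|\le4\}\times[-2,0]$. White's regularity theorem, \cite{W2}, bounds the curvature and its derivatives on $\{\frac12\le|x|\le2\}\times[-1,0)$. Hence the flow extends smoothly to $t=0$ on this annulus and converges smoothly to $\cC$ there as $\lambda\to0$. The planes are the same at every scale. Thus, near $x_0$, the limit $\Sigma_T$ is a union of graphs over punctured discs in these planes, with gradients going to zero at the origin.
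\end{proof}

\begin{Rem}
The error allowed in (L$'$) also covers monotone Lagrangians in $\CC^2$, as studied in \cite{N2}. Here the angle is circle valued, and the form $\langle Ix,\cdot\rangle-2T_*\,d\theta$ is exact on $\Sigma_0$ for some constant $T_*$. As in \cite{N2}, $\langle Ix,\cdot\rangle-2(T_*-t)\,d\theta=dv$ on $\Sigma_t$, where $v$ solves the heat equation and so is bounded. If $T<T_*$, then $\tilde\theta=-v/(2(T_*-t))$ and $|H-I\nabla\tilde\theta|$ are bounded. After rescaling, the second quantity is at most $C\lambda\le C\delta^2$, so (L$'$) holds. Theorems \ref{t:main} and \ref{t:eff} and their corollaries therefore hold for monotone flows with $T<T_*$.
\end{Rem}

\end{document}
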